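\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage{cite}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sd}{\mathsf d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\title[The cube inequality with smooth fibres]{The cube inequality with smooth fibres\\ in all dimensions}
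\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks
\begin{document}
\begin{abstract}
We construct smooth, almost stable substitutes for singular \(\mu\)-bubbles in every dimension. This extends the weighted cube inequality to fibres of any dimension. Gromov's band width conjecture and Rosenberg's \(S^1\)-stability conjecture follow for all closed manifolds of dimension at least five.
\end{abstract}

\maketitle

\section{Introduction}

Gromov's cube inequality is the lowest case of a statement about fibres~\cite[Section~5]{Gromov}. Let \((X^n,g)\) be a compact Riemannian manifold and \(1\le l\le n\). Let \(B_1^\pm,\ldots,B_l^\pm\) be nonempty closed sets covering \(\partial X\), with
\[
d_i=\dist_g(B_i^-,B_i^+)>0.
\]
A \emph{fibre} is a closed submanifold \(Y=h^{-1}(0)\), possibly empty, where \(h:X\to\R^l\) is smooth, has \(0\) as a regular value, and satisfies \(\pm h_i>0\) on \(B_i^\pm\). The statement is
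\begin{equation}\label{eq:classical}
R_g>4\pi^2\frac{n-1}{n}\sum_{i=1}^ld_i^{-2}\ \Longrightarrow\ \text{some fibre admits positive scalar curvature}.
\end{equation}
For \(n\le7\) it follows from the \(\mu\)-bubble form of the Schoen--Yau descent~\cite{SY,Gromov,Rade}. In higher dimensions minimizers can be singular. Generic regularity removes the singularities of area minimizers for \(n\le11\)~\cite{HS,Smale,CMS,CMSW}. Dirac operators give width bounds in all dimensions when the fibre carries an index obstruction~\cite{Cecchini,Zeidler,WXY}.

The descent naturally involves the weighted scalar curvature
\[
\cS_N(g,f)=R_g+2\Delta_gf-\Bigl(1+\frac1{N-n}\Bigr)|df|_g^2 ,
\]
where \(n\) is the dimension of the manifold at hand, and \(\cS_N=0\) in dimension zero. Building on Bi--Zhu~\cite{BZ} and OpenAI~\cite{OAI}, Bi~\cite{Bi} proved in all dimensions that
\begin{equation}\label{eq:Bi}
\min\cS_N(g,f)\le4\pi^2\frac{N-1}N\sum_{i=1}^nd_i^{-2}
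\end{equation}
if the \(B_i^\pm\) are the preimages of the faces under a map \((X,\partial X)\to([-1,1]^n,\partial[-1,1]^n)\) of nonzero degree. This argument and its relatives~\cite{BZ,Jia} keep later slices away from earlier singular sets. They do not produce smooth fibres of large dimension. We show that such fibres exist.

\begin{theorem}\label{thm:cube}
Let \(N<0\) or \(n<N\le\infty\), let \(f\in C^\infty(X)\), and let \(\varepsilon>0\). There are a fibre \(Y\) and \(f_Y\in C^\infty(Y)\) such that
\[
\cS_N(g|_Y,f_Y)\ge\cS_N(g,f)-4\pi^2\frac{N-1}N\sum_{i=1}^ld_i^{-2}-\varepsilon\quad\text{on }Y.
\]
The coefficient is optimal for all \(n\) and \(l\).
\end{theorem}

The case \(l=n\) contains \eqref{eq:Bi}, since nonzero degree forces \(Y\ne\varnothing\). Taking \(f=0\) and \(N\) close to \(n\) gives \eqref{eq:classical} for all \(n\) and \(l\).

\begin{corollary}\label{cor:width}
Let \(Y_0\) be a closed connected manifold of dimension at least five with no metric of positive scalar curvature.
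\begin{enumerate}
\item Every metric on \(Y_0\times[-1,1]^l\) satisfies \(\min R_g\le4\pi^2\frac{n-1}n\sum_id_i^{-2}\). Here \(n=\dim Y_0+l\), and the \(d_i\) are the distances between opposite faces.
\item Neither \(Y_0\times\R\) nor \(Y_0\times S^1\) has a complete metric of positive scalar curvature.
\end{enumerate}
\end{corollary}

Part (1) with \(l=1\) is Gromov's band width conjecture~\cite[11.12, Conjecture~C]{Gromov18}. Part (2) was conjectured by Rosenberg--Stolz~\cite{RS} and Rosenberg~\cite[Conjecture~1.24]{Rosenberg}. R\"ade~\cite{Rade} proved the band width and \(S^1\)-stability conjectures for oriented \(Y_0\) of dimension five or six. Both fail in dimension four; see \cite{LeBrun}.

Everything rests on a single step of descent. On a closed manifold, put \(d\mathfrak m=e^{-f}d\mathrm{vol}\), use the same symbol for weighted area, and set
\[
\cJ(E)=\int_{\partial^*E}d\mathfrak m-\int_E\Phi\,d\mathfrak m .
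\]

\begin{theorem}\label{thm:bubble}
Let \((M^n,g)\) be closed, \(f,\Phi\in C^\infty(M)\), and \(N<0\) or \(n<N\le\infty\). There are open sets \(\Omega_i\) with smooth boundaries \(\Sigma_i\), functions \(f_i\in C^\infty(\Sigma_i)\), and \(\varepsilon_i\to0\) such that
\[
\cS_N(g|_{\Sigma_i},f_i)\ge\cS_N(g,f)+\frac N{N-1}\Phi^2+2\nu\Phi-\varepsilon_i ,
\]
where \(\nu\) is the outward normal. The \(\Omega_i\) converge in \(L^1\) to a minimizer \(\Omega\) of \(\cJ\), and every neighborhood of \(\spt|D\chi_\Omega|\) eventually contains \(\Sigma_i\).
\end{theorem}

We do not prove generic regularity, and the \(\Sigma_i\) are not claimed to be \(\mu\)-bubbles for nearby smooth data. They come from minimizers of \(\cJ\) plus a small nonlocal penalty, which acts at each scale where the set is not flat.

The penalty has one term for each dimension \(k\) of the axis of a singular cone \(\R^k\times\mathbf C_0\). The link of \(\mathbf C_0\) has an unstable direction orthogonal to the translations. The \(k\)th term is a function of the first variation in this direction, with a sharp maximum at zero. A minimizer with the symmetries of the cone would have to sit at this maximum, and would then be unstable. Each term is much smaller than the terms of higher level, and their force is included in the first variation that it measures. Up to small errors, each term sees only a thin tube around a sphere, on which the distance to any point of the axis is nearly constant. This preserves the monotonicity formula, with an error smaller than every term. Federer's dimension reduction~\cite{Federer} then leaves no singular point.

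Unstable modes are used to avoid singularities in \cite{HS,CM}, and a concave kink is the source of instability in the free boundary problem of Monneau--Weiss~\cite{MW}. The curvature identities in Section~\ref{sec:stability} and the barriers in Section~\ref{sec:descent} follow \cite{BZ,Bi}.

\subsection*{AI disclosure}
This note was written by an AI model and has not been refereed.

\section{Penalized minimizers}\label{sec:min}

In Sections~\ref{sec:min}--\ref{sec:removal}, \(n\ge8\) and \(m=n-1\). For a set \(E\) of locally finite perimeter write \(\mu=|D\chi_E|\) and \(\Sigma=\spt\mu\). Let \(\nu\) be the outward normal, \(A\) the second fundamental form, and \(H=\dv_\Sigma\nu\). We use the standard compactness and regularity theory for perimeter minimizers and \(\Lambda\)-minimizers~\cite[Part~III]{Maggi}. Put
\[
\fe(y,r)=r^{-n}\inf_\Pi|(E\triangle\Pi)\cap B_r(y)| ,
\]
where \(\Pi\) runs over all half-spaces, in normal coordinates at \(y\). Fix \(\theta=\theta(n)>0\) so that a perimeter minimizer in \(B_1\) with \(\fe(0,1)\le2\theta\) agrees in \(B_{9/10}\) with the subgraph of a function whose first and second derivatives are at most one. Set \(\theta_1=4^{-n}\theta/100\).

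\begin{definition}
A \emph{penalty} of size \(\Lambda\) and range \(R_*\) is an \(O(n)\)-invariant function \(F\) on measurable subsets of \(\R^n\) such that
\[
-\Lambda\le F\le0,\qquad|F(E)-F(E')|\le\Lambda|(E\triangle E')\cap B_{R_*}|,
\]
and \(F(E)=0\) whenever \(\fe(0,4)<\theta_1\).
\end{definition}

For \(0<z_1<z_0\) and \(E_{x,z}=z^{-1}\exp_x^{-1}(E)\), consider
\begin{equation}\label{eq:functional}
\cJ(E)+\int_{z_1}^{z_0}\!\int_MF(E_{x,z})\,d\mathfrak m(x)\,\frac{dz}{z^2}.
\end{equation}
On closed \(M\), minimizers exist because the second term is \(L^1\)-continuous. We also allow \(M=\R^n\) with \(f=\Phi=0\), and call a minimizer under compactly supported changes a \emph{Euclidean minimizer}. Let \(r_0\) be a small constant depending on \((M,g,f,\Phi)\), with \(r_0=\infty\) for \(\R^n\). Define
\[
\rho(y)=\sup\{r\le r_0:\fe(y,r)\le2\theta\},\qquad\sup\varnothing=0 .
\]
Call \((x,z)\) \emph{active} if \(\fe(x,4z)\ge\theta_1\).

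\begin{lemma}\label{lem:apriori}
Fix \(R_*\). If \(\Lambda\) and \(z_0/r_0\) are small, every minimizer \(E\) of \eqref{eq:functional} has the following properties for \(r\le r_0\).
\begin{enumerate}
\item If \(\fe(y,r)\le2\theta\), then \(\fe(y',s)<\theta_1\) for \(y'\in B_{3r/4}(y)\) and \(s\le c_nr\). In \(B_{r/2}(y)\), the set \(E\) is a subgraph with scale-invariant \(C^{1,1/2}\) bounds, and \(|H-\nu f-\Phi|\le C\Lambda/r\).
\item We have \(\mu(B_r)\le C_nr^m\). For \(t\le r\), the set \(\{\rho\le t\}\cap B_r\) is covered by \(C_n(r/t)^{m-3}\) balls of radius \(t\).
\item For all competitors, \(\cJ(E)\le\cJ(E')+C\Lambda\int_{E\triangle E'}\rho^{-1}\). Moreover \(\int_{B_r}\rho^{-1}\le Cr^m\).
\end{enumerate}
No constant depends on \(z_0,z_1\), and \(c_n,C_n\) depend only on \(n\).
\end{lemma}

\begin{proof}
Let \(\rho_1(y)\) be the infimum of those \(z\in[z_1,z_0]\) for which \(y\in B_{R_*z}(x)\) with \((x,z)\) active. At an inactive pair, \(F(E'_{x,z})\le0=F(E_{x,z})\). Hence
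\begin{equation}\label{eq:rho1}
\cJ(E)\le\cJ(E')+C\Lambda\int_{E\triangle E'}\rho_1^{-1}.
\end{equation}
Say that \(E\) is \(\eta\)-minimal up to \(r_*\) if \(P(E;B_s)\le P(E';B_s)+\eta s^m\) whenever \(E\triangle E'\Subset B_s\) and \(s\le r_*\). Suppose this holds with \(\eta=\eta(n)\) small and \(r_*\le4r_0\). For the moment, replace \(r_0\) by \(r_*/4\) in the lemma and in the definition of \(\rho\).

Comparison gives the area bound, and rescaled limits as \(\eta,r_0\to0\) minimize perimeter. Compactness gives the first assertion of (1) for \(c_n^2r\le s\le c_nr\), and iteration gives it for smaller \(s\).

The singular set of a perimeter minimizer is \(\mathcal H^{m-3}\)-null. By compactness there is \(t_0(n)>0\) such that \(\{\rho\le t_0s\}\cap\overline B_s\) is covered by balls of radii \(s_i\in[t_0s,s/2]\) with \(\sum s_i^{m-3}\le s^{m-3}\). Repeat this in every ball of radius at least \(t/t_0\). This proves (2); compare \cite{CN}.

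Now \(\rho_1\ge c\rho\), and \(\int_{B_s}\rho^{-1}\le Cs^m\) for \(s\le2r_*\). By \eqref{eq:rho1}, \(E\) is \(\eta\)-minimal up to \(2r_*\), provided \(\Lambda\) is small and, for closed \(M\), \(r_0\) is small. Since \(\rho_1\ge z_1\), it is \(\eta\)-minimal up to some positive radius, and therefore up to \(4r_0\). This gives (3). In the situation of (1), \(E\) minimizes \(\cJ\) in \(B_{2r/3}(y)\) up to \(C\Lambda r^{-1}|E\triangle E'|\), and is \(L^1\)-close to a smooth minimizer. The rest of (1) follows.
\end{proof}

\section{The penalty}\label{sec:penalty}

We work in \(\R^n\). For a large integer \(J=J(n)\) and small \(\delta>0\), set
\[
\epsilon=\delta^J,\qquad\lambda_k=\delta^{-(10n)^{k-n}},\qquad\epsilon_k=\lambda_k^2\epsilon,\qquad\tau_k=\lambda_k^{-3}\qquad(0\le k\le n-7).
\]
Thus \(\lambda_{k+1}=\lambda_k^{10n}\) and \(\delta\lambda_k^{100n}\to0\). Constants are independent of \(\delta\). The exponent in a bound \(\delta^{-C}\) is also independent of \(J\). We choose \(J\) so that \(\delta^{-C}\epsilon^{1/(2n)}\le\delta\) for the finitely many such exponents below.

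Fix a \emph{level} \(k\in\{0,\ldots,n-8\}\). Write \(\xi=(\xi',\xi'')\in\R^k\times\R^{n-k}\) and \(r=|\xi''|\). We call \(\R^k\times\{0\}\) the \emph{axis} and \((\xi',r)\) the \emph{base coordinates}. Let \(\mathfrak s_k\) be spanned by the vector fields \(\partial_1,\ldots,\partial_k,\xi\). It generates a group \(\cG_k\), which acts simply transitively on the base \(\R^k\times(0,\infty)\).

For \(X=b+b_0\xi\) with \(|X|^2=|b|^2+b_0^2\le1\), put
\[
\sd_R(X)=\sup_{|t|\le1}|(E\triangle e^{tX}E)\cap B_R|,\qquad\sd_R^k=\sup\{\sd_R(X):X\in\mathfrak s_k,\ |X|\le1\}.
\]
Write \(X=X'+e\), with \(X'\in\mathfrak s_k\) and \(e\) a constant vector normal to the axis. Then \(e^{tX}e^{-tX'}\) is the translation by \(\bigl(\int_0^te^{b_0s}ds\bigr)e\). Composing \(O(1/|e|)\) such translations gives
\begin{equation}\label{eq:compose}
|e|\,\sd_1(e/|e|)\le C\bigl(\sd_{10}(X)+\sd_{10}^k\bigr).
\end{equation}

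\subsection*{Test functions}
Let \(\chi_0\) be a cutoff equal to one on \([0,\theta/2]\) and to zero on \([\theta,\infty)\). Convolve \(\chi_0(\fe(\cdot,\rho_0))\) with a radial mollifier of radius \(\rho_0/10\) to obtain \(\vartheta\). In each \(C^j\) norm, \(\vartheta\) is bounded and depends on \(E\) in an \(L^1\)-Lipschitz way. For \(v=(v_0,v'')\in\R\times\R^{n-k}\), set
\[
\psi_v(\xi)=\vartheta(0,\xi''/r)\,(v_0r+v''\cdot\xi'').
\]
Write \(\cL=\Delta+|A|^2\) for the Jacobi operator of a minimal hypersurface.

\begin{lemma}\label{lem:index}
There are \(\rho_0,c_0>0\), depending only on \(n\), with the following property. If \(E\) is a \(\cG_k\)-invariant perimeter minimizer with \(\fe(0,1)\ge2\theta\), and \(Z=\Sigma\cap\{\xi'=0,\ r=1\}\) is its link, then
\[
-\int_Z\psi_v\cL\psi_v\le-c_0|v|^2 .
\]
\end{lemma}

\begin{proof}
Put \(u=v_0+v''\cdot\xi''\) and \(d=\dim Z\). The function \(\vartheta\) vanishes near the singular set, and \(\Delta_Z\xi''=-d\,\xi''\). So the left side equals
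\[
\int_Z\bigl(|\nabla\vartheta|^2u^2-d\,v_0\vartheta^2u-\vartheta^2|A|^2u^2\bigr).
\]
Lemma~\ref{lem:apriori} with \(F=0\) gives \(|Z\cap\{\vartheta\ne1\}|\le C\rho_0^3\). Also \(|\nabla\vartheta|\le C/\rho_0\) and \(\int_Z\xi''=0\). For \(|v|=1\), the first two terms therefore sum to \(-d\,v_0^2|Z|+O(\rho_0)\).

If the lemma fails, letting \(\rho_0,c_0\to0\) gives a nonflat minimizing cone and a unit vector \(v\) with \(v_0=0\) and \(|A|\,v''\cdot\xi''=0\) on the regular part. An open piece of a hyperplane has \(A=0\). Thus \(A\equiv0\) and the cone is flat, a contradiction.
\end{proof}

Fix this \(\rho_0\). Choose a smooth \(\omega_0\ge0\) of integral one, supported in the unit ball of \(\R^{k+1}\). With \(\tau=\tau_k\) and \(\psi=\psi_v\), put
\[
\omega=\tau^{-k-1}\omega_0\Bigl(\frac{\xi'}\tau,\frac{r-1}\tau\Bigr),\qquad\phi=\omega\psi,\qquad T=\{|(\xi',r-1)|\le2\tau\}.
\]

\subsection*{The first variation of the link}
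We need a version of this quantity that is continuous in \(L^1\). Choose a radial \(K\in C_c^\infty(B_1\setminus B_{1/2})\) with \(\int K|\xi|=1\) and \(\int K|\xi|^j=0\) for \(2\le j\le10J\). Set
\[
H_E(y)=\frac{c_1}\delta\int K(\xi)\bigl(1-2\chi_E(y+\delta\xi)\bigr)d\xi,\qquad
\nu_E(y)=c_2\int K(\xi)\,\xi\bigl(1-2\chi_E(y+\delta\xi)\bigr)d\xi .
\]
Suppose \(\partial E\) has uniform smooth bounds and \(y\in\partial E\). The means of \(1-2\chi_E(y+s\xi)\) and of \(\xi(1-2\chi_E(y+s\xi))\) over \(|\xi|=1\) are smooth in \(s\ge0\). Their leading terms are multiples of \(sH\) and \(\nu\). For suitable \(c_1(n),c_2(n)\), Taylor's formula gives
\begin{equation}\label{eq:kernel}
H_E=H+O(\epsilon^4),\qquad\nu_E=\nu+O(\epsilon^4)\quad\text{in }C^1(\partial E).
\end{equation}
Since \(\tau\ge\delta^{1/2}\), the same bounds hold for the first variations along the normal speed \(\phi\).

For any measurable \(E\), define
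\[
\kappa=\int_E\dv(\psi\nabla\omega),\qquad a=\int_E\dv(\phi H_E\nu_E)+\kappa,\qquad\mathsf t(e)=\int_E\partial_e\phi .
\]
With \(\psi\) held fixed, \(a\) is a cubic polynomial in \(\chi_E\). Let the smooth function \(\Psi\) be its gradient. It is supported within distance \(\delta\) of \(\spt\phi\), and so in \(T\). Finally, for a radius \(R\) fixed below, put
\[
\mathcal E=\min\Bigl\{3,\ \frac{\sd_R^k}{\lambda_k^8\epsilon}+\sup_e\frac{\lambda_{k+1}\epsilon+\lambda_k^{12}|\mathsf t(e)|}{\sd_1(e)}+\frac\theta{10\,\fe(0,1)}\Bigr\},
\]
where \(e\) runs over unit vectors normal to the axis. When \(\mathcal E\) is small, \(E\) is nonflat, nearly \(\cG_k\)-invariant, and has no further symmetry, while \(\phi\) is nearly orthogonal to the translations. The \(L^1\)-Lipschitz constant of \(\mathcal E\) is at most \(C/(\lambda_k^8\epsilon)\).

\subsection*{Labels}
A \emph{label} of level \(k\) is a triple \(\alpha=(x,z,c)\) with
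\[
x\in\R^n,\qquad z>0,\qquad c=(s,O,v)\in[1,2]\times O(n)\times S^{n-k}.
\]
Let \(dc\) be the uniform probability measure and \(d\alpha=z^{-2}dx\,dz\,dc\). Put \(r_\alpha=sz\) and \(\iota_\alpha(\xi)=x+r_\alpha O(\xi-e_n)\). Working \emph{in the frame of \(\alpha\)} means replacing \(E\) by \(\iota_\alpha^{-1}E\). This defines numbers \(a_\alpha,\kappa_\alpha,\mathcal E_\alpha\). We also set
\[
T_\alpha=\iota_\alpha T,\quad\omega_\alpha=r_\alpha^{-m}\,\omega\circ\iota_\alpha^{-1},\quad\phi_\alpha=r_\alpha^{1-m}\phi\circ\iota_\alpha^{-1},\quad\Psi_\alpha=r_\alpha^{-n}\,\Psi\circ\iota_\alpha^{-1}.
\]
Note that \(x\in T_\alpha\). Call \(\alpha\) \emph{admissible} if \(\mathcal E_\alpha\le2\). For a minimizer and an admissible \(\alpha\), Lemma~\ref{lem:apriori}(1) gives
\begin{equation}\label{eq:scale}
D^{-1/2}r_\alpha\le\rho\le D^{1/2}r_\alpha\quad\text{on }\spt\phi_\alpha\cup\spt\Psi_\alpha ,
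\end{equation}
where \(D=D(n)\) does not depend on \(R\).

With \(Q=\log^2\delta\), define weights
\[
p_\alpha=\frac{(1-\mathcal E_\alpha)_+^Q}{2^{-Q}+\int(1-\mathcal E_{(x,z,c')})_+^Q\,dc'} .
\]
Then \(\int p_\alpha\,dc\le1\). The \(Q\)th root of the denominator is at least \(1/2\). By H\"older's inequality, for \(z=1\),
\begin{equation}\label{eq:plip}
E\mapsto p\in L^1(dc)\ \text{ has \(L^1\)-Lipschitz constant at most }CQ/(\lambda_k^8\epsilon).
\end{equation}
If \(\beta\) has higher level than \(\alpha\) and \(D^{-1}\le r_\beta/r_\alpha\le D\), set
\[
q_{\alpha\beta}=\int_E\dv(\Psi_\beta\,\phi_\alpha\,\nu_E),
\]
with \(\nu_E\) formed in the frame of \(\alpha\). For all other pairs set \(q_{\alpha\beta}=0\).

Let \(A_0=A_0(n)\ge1\) be a constant, fixed in Proposition~\ref{prop:symmetry}. Choose a smooth even function \(G\), nonincreasing on \([0,\infty)\), with
\[
G(t)=-\tfrac12A_0t^2\ \text{ on }[0,1],\qquad G'\le-1\ \text{ on }[1,\lambda_0],\qquad G\ge-C\lambda_0,\qquad G''\le C/\lambda_0,
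\]
and with each derivative of positive order bounded independently of \(\delta\).

Regard the families \(a,p,q\) as independent variables. By downward induction on the level \(k\) of \(\alpha\), define
\begin{equation}\label{eq:network}
\begin{gathered}
\ell_\alpha=a_\alpha+\frac d{dt}\Big|_{t=0}\cR_{>k}(a+tq_\alpha,p,q),\qquad q_\alpha=(q_{\alpha\beta})_\beta,\\
\cR_k=\int_{\text{level }k}\epsilon_k^2\,G(\ell_\alpha/\epsilon_k)\,p_\alpha\,d\alpha,\qquad\cR_{>k}=\sum_{j>k}\cR_j .
\end{gathered}
\end{equation}
Derivatives of \(\cR_j\) are always taken under the integral. By induction, \(\ell_\alpha\) involves only labels whose scale ratio to \(\alpha\) lies in \([D_*^{-1},D_*]\) and whose centers lie within \(D_*r_\alpha\) of \(x\). Here \(D_*\) depends only on \(n\) and \(D\). We fix \(R\) much larger than \(D_*\).

Now insert the values \(a(E),p(E),q(E)\), and set
\[
F_k(E)=\int\epsilon_k^2\,G(\ell_\alpha/\epsilon_k)\,p_\alpha\,dc\quad\text{at }(x,z)=(0,1),\qquad F=\sum_{k=0}^{n-8}F_k .
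\]
The construction commutes with similarities. So the penalty term in \eqref{eq:functional} is \(\sum_k\cR_k\), integrated over \(z_1\le z\le z_0\).

\begin{lemma}\label{lem:crude}
The function \(F\) is a penalty of size \(\Lambda=\delta^{-C}\epsilon\) and range \(R_*(n)\).
\end{lemma}

\begin{proof}
At unit scale, \(a\) and \(q\) are bounded and \(L^1\)-Lipschitz with constants \(\delta^{-C}\), and \(p\) is \(\epsilon^{-1}\)-Lipschitz. By induction, \((\ell_\alpha-a_\alpha)/\epsilon\) is a function of \((a/\epsilon,p,q)\) whose derivatives up to any fixed order are at most \(\delta^{-C}\). This gives the Lipschitz bound. Also \(-C\lambda_0\epsilon_k^2\le F_k\le0\), and \(p_\alpha\ne0\) forces \(\fe(0,4)\ge\theta_1\).
\end{proof}

\subsection*{Estimates on minimizers}
From now on \(E\) is a Euclidean minimizer for this penalty. We need bounds that lose no power of \(\tau\).

\begin{lemma}\label{lem:feature}
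In the frame of an admissible label, the following hold.
\begin{enumerate}
\item We have \(a=\int H\phi\,d\mu+\kappa+O(\delta\epsilon)\), and \(\nu_E\cdot\nu=1+O(\delta)\) on \(\Sigma\cap\spt\phi\).
\item Within distance \(\epsilon^{1/(2n)}\) of \(\Sigma\), we have \(\Psi=-\omega\cL\psi+O(\delta)\). Here \(\cL\psi\) is evaluated on a minimal graph locally \(\epsilon^{0.9}\)-close to \(\Sigma\) in \(C^1\). In particular \(|\Psi|\le C\tau^{-k-1}\) there, and \(\int(|\Psi|+|\phi|)\,d\mu\le C\).
\item If \(u=\chi_{E'}-\chi_E\) and \(\|u\|=\|u\|_{L^1(B_4)}\le\epsilon^{0.9}\), then \(|a(E')-a(E)-\int\Psi u|\le\delta\|u\|\).
\end{enumerate}
\end{lemma}

\begin{proof}
Near \(\spt\phi\), Lemma~\ref{lem:apriori} shows that \(\Sigma\) is a graph with \(|H|\le C\Lambda\) over discs of fixed size. Solve the minimal surface equation with the same boundary values. Locally, \(\Sigma\) is then the graph of a function \(u_1\) over a minimal graph \(\Gamma\) with uniform smooth bounds, and \(\|u_1\|_{C^1}\le\epsilon^{0.9}\). A fixed partition of unity reduces the computations to one such piece.

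By Fubini's theorem, there is a \(\cG_k\)-invariant set \(E^\circ\) with
\begin{equation}\label{eq:Ecirc}
\bigl|(E\triangle E^\circ)\cap\{|\xi'|\le1,\ \tfrac12\le r\le2\}\bigr|\le C\sd_R^k\le C\lambda_k^8\epsilon .
\end{equation}
For unit \(X\in\mathfrak s_k\), this gives \(|\int_\Gamma\varphi\,X\cdot\nu|\le C\epsilon^{0.9}\|\varphi\|_{C^1}\) for all test functions \(\varphi\). By interpolation, \(|X\cdot\nu|\le C\epsilon^{0.4}\) on \(\Gamma\).

First take \(\Gamma\) as the boundary. By \eqref{eq:kernel}, \(H_E=O(\epsilon^4)\) along \(\Gamma\). Since \(K\) is even, the gradient of \(a-\kappa\) on \(\Gamma\) is, up to \(O(\epsilon^3)\), the variation of \(H_E\) along the normal speed \(\phi\). This is \(-\cL\phi+O(\epsilon^3)\). Taylor expansion gives \(a-\kappa=-\int_\Gamma u_1\cL\phi+O(\delta^{-C}\epsilon^{1.8})\) for \(E\). The weak form of \(\int H\phi\,d\mu\) has the same expansion. With \eqref{eq:kernel}, this proves (1).

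On an invariant hypersurface, \(\Delta_\Gamma\omega=\Delta\omega-\omega_r/r\) and \(\nabla\psi\cdot\nabla\omega=\psi\omega_r/r\). Hence
\[
-\cL(\omega\psi)+\dv(\psi\nabla\omega)=-\omega\cL\psi .
\]
On our \(\Gamma\) the error in this identity is \(O(\delta^{-C}\epsilon^{0.4})\). The function \(\Psi\) is \(\delta^{-C}\)-Lipschitz in the point and in the set. Also \(\Sigma\) is uniformly transverse to the level sets of the base coordinates near \(\spt\phi\). This proves (2).

In (3), the Taylor remainder for fixed \(\psi\) is \(O(\delta^{-C}\|u\|^2)\). The change of \(\psi\) is \(O(\|u\|)\) in \(C^2\), and is supported where \(E\) is regular as above. It contributes \(O(\delta^{-C}\epsilon^{0.9}\|u\|)\), because \(H_E=O(\delta^{-C}\epsilon^{0.9})\) on \(\Sigma\) there and \(\kappa\) vanishes on \(E^\circ\).
\end{proof}

By Lemma~\ref{lem:feature} and \eqref{eq:scale}, for admissible \(\alpha,\beta\) of levels \(k<j\) with \(r_\alpha\) of order one,
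\begin{equation}\label{eq:q}
q_{\alpha\beta}=\int\Psi_\beta\phi_\alpha\,d\mu+O(\delta\tau_k^{-n}),\qquad|q_{\alpha\beta}|\le C\tau_k^{-k-1}.
\end{equation}
For a signed measure \(u\) and a label \(\beta=(x,z,c)\) of level \(j\), write
\[
[u]_\beta=z^{-n}\tau_j^{-j-1}|u|(T_\beta).
\]

\begin{lemma}\label{lem:align}
Let \(\beta\) be admissible of level \(j\).
\begin{enumerate}
\item In the frame of \(\beta\), if \(|X|\le1\) and \(X=X'+e\) as in \eqref{eq:compose}, then
\[
\lambda_{j+1}\epsilon\,|e|+\lambda_j^{12}|\mathsf t(e)|\le C\bigl(\sd_{10}(X)+\lambda_j^8\epsilon\bigr).
\]
\item Let \(\alpha\) be admissible of level \(k\le j\), with \(T_\alpha\cap T_\beta\ne\varnothing\) and scale ratio in \([D_*^{-1},D_*]\). Then the base coordinates of \(\alpha\) oscillate by at most \(C\tau_j\) on \(T_\beta\).
\item If \(p'\ge0\) is supported on admissible labels of level \(j\) and \(\int p'\,dc\le1\), then
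\[
\int_{t\le z\le2t}p'_\beta\,[u]_\beta\,d\beta\le Ct^{-1}|u|(\R^n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:compose} and \(\mathcal E_\beta\le2\).

The fields in the algebra \(\mathfrak s_k\) of \(\alpha\) have \(\sd_{10}\le C\lambda_k^8\epsilon\) in the frame of \(\beta\), after multiplication by a fixed small constant. By (1), they lie within \(C\lambda_j^8/\lambda_{j+1}\le\tau_j\) of \(\mathfrak s_j\). In the frame of \(\alpha\) they include the gradients of \(\xi_1,\ldots,\xi_k\) and \(|\xi|^2/2\). This gives (2).

For (3), fix a point \(y\). By (2), the centers \(x\) of all labels in question with \(y\in T_\beta\) lie in one tube of volume \(C\tau_j^{j+1}t^n\). Apply Fubini's theorem.
\end{proof}

For a signed measure \(u\), put \(\dot a_\beta[u]=\int\Psi_\beta\,du\). Write \(\ell_\alpha(u)\) and \(F_k(u)\) for the values at \((a(E)+\dot a[u],p(E),q(E))\). Primes denote derivatives in \(a\) along such directions. A function \(\varphi\) on \(\Sigma\) is identified with \(\varphi\mu\). Call \(u\) \emph{thin} if, on the support of each \(\Psi_\beta\) involved, it is carried by the \(\epsilon^{1/(2n)}r_\beta\)-neighborhood of \(\Sigma\). Then \(|\dot a_\beta[u]|\le C[u]_\beta\) by Lemma~\ref{lem:feature}.

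\begin{lemma}\label{lem:derivatives}
Let \(\alpha=(0,1,c)\) be admissible of level \(k\).
\begin{enumerate}
\item The value \(\ell_\alpha(u)\) depends only on \(u|_{T_\alpha}\). For thin \(u\) and bounded \(\varphi\), at every value of \(a\),
\[
|\ell_\alpha'[u]|\le C[u]_\alpha,\qquad|\ell_\alpha'[\varphi]|\le C\sup|\varphi|,\qquad|\ell_\alpha''[u,\varphi]|\le C\epsilon_{k+1}^{-1}[u]_\alpha\sup|\varphi| .
\]
In the last bound, \([u]_\alpha\) can be replaced by \(\sup|u|\) if \(u\) is a function on \(\Sigma\).
\item If \(u=\chi_{E'}-\chi_E\) and \(\|u\|=\|u\|_{L^1(B_{R_*})}\le\epsilon_k\), then
\[
|\ell_\alpha(E')-\ell_\alpha(u)|\le\lambda_k^{-5}\|u\|,\qquad|F_k(E')-F_k(u)|\le\epsilon\|u\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Keep \(q=q(E)\). Let \(a\) be arbitrary, and let \(p\ge0\) be any weight on admissible labels with \(\int p\,dc\le1\). We have
\begin{equation}\label{eq:expand}
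\ell_\alpha-a_\alpha=\sum_{j>k}\int_{\text{level }j}\epsilon_j\,G'(\ell_\beta/\epsilon_j)\,\partial\ell_\beta[q_\alpha]\,p_\beta\,d\beta .
\end{equation}
By downward induction, every label involved in \(\ell_\alpha\) has its tube in \(T_\alpha\). Indeed, if \(\beta\) contributes to \eqref{eq:expand}, then \(T_\beta\) meets \(\spt\omega_\alpha\). So \(T_\beta\subset T_\alpha\) by Lemma~\ref{lem:align}(2), since \(\tau_j/\tau_k\to0\).

For a direction \(\eta=(\dot a,\dot p)\), put \(\|\eta\|=\sup|\dot a_\beta|+\sum_j\epsilon_j\sup_{x,z}\int_{\text{level }j}|\dot p|\,dc\), taken over the labels involved. We claim that for \(i\ge1\),
\begin{equation}\label{eq:claim}
|\partial^i\ell_\alpha[\eta_1,\ldots,\eta_i]|\le C_i\,\epsilon_{k+1}^{1-i}\,\|\eta_1\|\cdots\|\eta_i\| ,
\end{equation}
and that \(\|\eta_1\|\) can be replaced by \([u]_\alpha\) when \(\eta_1=(\dot a[u],0)\) with \(u\) thin. At the top level \(\ell_\alpha=a_\alpha\), and this is clear. In general, differentiate \eqref{eq:expand}. Each derivative falls on \(p_\beta\), on a derivative of \(G\), or on a derivative of \(\ell_\beta\). By induction it costs at most \(C/\epsilon_j\). By \eqref{eq:q}, the direction \(q_\alpha\) costs \(C\tau_k^{-k-1}\). The centers of the contributing \(\beta\) lie in \(T_\alpha\), which has volume \(C\tau_k^{k+1}\). This gives \eqref{eq:claim}. For the variant, each term has a factor \([u]_\beta\) in place of \(\|\eta_1\|\), and we apply Lemma~\ref{lem:align}(3) to \(u|_{T_\alpha}\). This proves (1).

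In (2), all labels involved that have \(p(E')\ne0\) are admissible for \(E\). First move \((a(E)+\dot a[u],p(E))\) linearly to \((a(E'),p(E'))\). By Lemma~\ref{lem:feature}(3) and \eqref{eq:plip}, this direction has norm at most \(CQ\lambda_k^{-6}\|u\|\), and \eqref{eq:claim} applies. Then change \(q\), which costs \(\delta^{-C}\epsilon\|u\|\) by the proof of Lemma~\ref{lem:crude}. This gives the first bound. The second follows from it, \eqref{eq:plip}, and \(|G|\le C\lambda_0\).
\end{proof}

\section{Removal of the singular set}\label{sec:removal}

We first show that a nonflat minimizer cannot be too symmetric.

\begin{proposition}\label{prop:symmetry}
Let \(A_0\) be large in terms of \(n\), and let \(0\le k\le n-7\). There is no sequence of Euclidean minimizers with \(\delta\to0\), \(z_1\to0\), \(z_0\to\infty\) and
\[
\fe(0,r)\ge2\theta\ \text{ for all }r\ge z_1,\qquad\sd_1^k=o(\epsilon_k).
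\]
\end{proposition}

\begin{proof}
Suppose there is one. After dilating by factors that tend to infinity slowly, we have
\begin{equation}\label{eq:symmetric}
|(E\triangle\gamma E)\cap B_L|=o(\epsilon_k)
\end{equation}
for every \(L\), uniformly for \(\gamma\) in compact subsets of \(\cG_k\). By Lemma~\ref{lem:apriori}, a subsequence converges to a \(\cG_k\)-invariant perimeter minimizer \(\mathbf C\) with \(\fe(0,1)\ge2\theta\). The convergence is \(C^1\) on the regular part. For \(k=n-7\) this is impossible, since minimizing cones in \(\R^7\) are flat. So let \(k\le n-8\), and assume the proposition for \(k+1\).

Let \(P=\R^k\times\{0\}\). The notation \(\psi_V\) now refers to \(\mathbf C\), and base coordinates refer to \(P\) unless a frame is named. Give the base the measure \(db=r^{m-k-1}dr\,d\xi'\). All estimates are uniform for \((x,z)\) in compact sets. The variations used below are supported where \(\rho\) is of order one. By \eqref{eq:scale}, the corresponding derivatives of \(\cR_j\) involve only a compact set of \((x,z)\).

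\smallskip
\emph{Step 1: the labels.}
The induction hypothesis and the factorization preceding \eqref{eq:compose} give \(\sd_1(e)\ge c\epsilon_{k+1}\) for all unit \(e\perp P\). If \(z\le\dist(x,P)\le2z\), choose \(s,O\) so that the axis of the label is \(P\). The conditions \(\mathsf t(e)=0\) are \(n-k\) linear equations for \(v\in\R^{n-k+1}\), so they have a unit solution. For this label \(\mathcal E\le1/8\). By the area bound, \(\mathcal E\le1/4\) on its \(\epsilon^2\)-neighborhood in the variable \(c\). Since \((3/2)^Q\) exceeds every power of \(1/\epsilon\),
\begin{equation}\label{eq:mass}
\int_{\text{level }k}p_\alpha\,dc\ge\tfrac12\qquad\text{if }z\le\dist(x,P)\le2z .
\end{equation}

Conversely, apply Lemma~\ref{lem:align}(1) to the generators of \(\cG_k\). The axis of every admissible \(\alpha\) of level \(k\) is within \(C\varkappa\) of \(P\) on bounded sets, where \(\varkappa=\lambda_k^8/\lambda_{k+1}\). Note that \(\varkappa\,\tau_k^{-n}\lambda_k^8\to0\). Likewise, the base coordinates oscillate by \(O(\tau_j)\) on admissible tubes of level \(j>k\). Put \(V_\alpha=(v_0,(Ov'')'')\). By Lemma~\ref{lem:feature}, on \(\Sigma\),
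\begin{equation}\label{eq:limits}
\phi_\alpha=\omega_\alpha\bigl(\psi_{V_\alpha}+o(1)\bigr),\qquad\Psi_\alpha=\omega_\alpha\bigl(-\cL\psi_{V_\alpha}+o(1)\bigr)+O(\delta),
\end{equation}
where \(\cL\psi_V\) is computed on \(\partial\mathbf C\) and extended continuously.

\smallskip
\emph{Step 2: the higher levels are almost concave.}
We have
\begin{equation}\label{eq:hessian}
\cR_j''[\varphi,\varphi']=\int\Bigl(G''(\ell_\beta/\epsilon_j)\,\ell_\beta'[\varphi]\,\ell_\beta'[\varphi']+\epsilon_jG'(\ell_\beta/\epsilon_j)\,\ell_\beta''[\varphi,\varphi']\Bigr)p_\beta\,d\beta .
\end{equation}
Lemmas~\ref{lem:align}(3) and~\ref{lem:derivatives} give the local bounds
\begin{equation}\label{eq:forces}
|\cR_j'[\varphi]|\le C\epsilon_j\|\varphi\|_1,\qquad|\cR_j''[\varphi,\varphi']|\le C\|\varphi\|_1\|\varphi'\|_\infty .
\end{equation}
Let \(\chi\ge0\) be either a fixed compactly supported smooth function on the base, or \(\omega_\alpha\) for an admissible \(\alpha\) of level \(k\). On admissible tubes of higher level, \(\chi\) oscillates by \(o(\sup\chi)\). So for bounded \(V\),
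\[
\ell_\beta'[\chi\psi_V]=\chi(x_\beta)\,\ell_\beta'[\psi_V]+o(\sup\chi),
\]
where \(x_\beta\) is the center of \(\beta\). The contributing \(\beta\) have \(p_\beta\,d\beta\)-measure \(O(1/\sup\chi)\). Since \(G''\le C/\lambda_0\) and \(\epsilon_j/\epsilon_{j+1}\to0\), \eqref{eq:hessian} gives \(\cR_{>k}''[\psi_V,\chi\psi_V]\le o(1)\). Put
\[
\mathcal B(V,\varphi)=-\int\varphi\,\cL\psi_V\,d\mu+\cR_{>k}''[\psi_V,\varphi].
\]
Lemma~\ref{lem:index}, \eqref{eq:q} and \eqref{eq:limits} now give, for fixed \(\chi\ge0\) and admissible \(\alpha\) of level \(k\),
\begin{equation}\label{eq:negative}
\mathcal B(V,\chi\psi_V)\le o(1),\qquad\ell_\alpha'[\psi_{V_\alpha}]\le-c_0+o(1).
\end{equation}

\smallskip
\emph{Step 3: the force of level \(k\) is almost invariant.}
Let \(\cG_k\) act on labels through \((x,z)\), so that \(\ell_{\gamma\alpha}(E)=\ell_\alpha(\gamma^{-1}E)\). The function \(\chi_{\gamma^{-1}E}-\chi_E\) is thin, since both sets are Lipschitz subgraphs on the relevant supports and \eqref{eq:symmetric} holds. By \eqref{eq:plip} and Lemmas~\ref{lem:align}(3) and~\ref{lem:derivatives},
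\begin{equation}\label{eq:invariant}
p_{\gamma\alpha}-p_\alpha\to0,\qquad p_\alpha(\ell_{\gamma\alpha}-\ell_\alpha)/\epsilon_k\to0\qquad\text{in }L^1_{\rm loc}(d\alpha)
\end{equation}
at level \(k\), locally uniformly in \(\gamma\). Also, \(\gamma\alpha\) is admissible if \(p_\alpha\ne0\).

Write \(G_\alpha'=G'(\ell_\alpha/\epsilon_k)\), and let \(b_\alpha\) be the base point of the center \(x\). Restrict the measure \(G'_\alpha V_\alpha\,p_\alpha\,d\alpha\) to \(z/2\le\dist(x,P)\le4z\), and push it forward by \(b_\alpha\). Its density with respect to \(db\) is bounded, and is asymptotically \(\cG_k\)-invariant in \(L^1_{\rm loc}\) by \eqref{eq:invariant}. Along a subsequence, it therefore converges in \(L^1_{\rm loc}\) to a constant vector \(\overline V\). Moving the axis of \(\alpha\) onto \(P\) changes \(\omega_\alpha\) by \(o(1)\), and the resulting functions form an approximate identity on the base. By \eqref{eq:limits}, integration over the same labels gives
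\[
\int G'_\alpha\phi_\alpha\,p_\alpha\,d\alpha\to\psi_{\overline V},\qquad\int G'_\alpha\Psi_\alpha\,p_\alpha\,d\alpha\to-\cL\psi_{\overline V}\qquad\text{in }L^1_{\rm loc}(\mu).
\]
By \eqref{eq:network} and \eqref{eq:q}, \(\ell'_\alpha[\varphi]=\int\Psi_\alpha\varphi\,d\mu+\cR_{>k}''[\phi_\alpha,\varphi]+o(1)\) for bounded \(\varphi\). With \eqref{eq:forces}, this gives
\begin{equation}\label{eq:forcek}
\cR_k'[\varphi]=\epsilon_k\bigl(\mathcal B(\overline V,\varphi)+o(1)\bigr).
\end{equation}

\smallskip
\emph{Step 4: the term \(\kappa\) averages out.}
Fix a smooth compactly supported probability measure \(d\gamma\) on \(\cG_k\). We claim that
\begin{equation}\label{eq:kappa}
\int\kappa_{\gamma\alpha}\,d\gamma=o(\epsilon_k)\qquad\text{if \(\alpha\) has level \(k\) and }p_\alpha\ne0 .
\end{equation}
Work in the frame of \(\alpha\), with \(\cG_k\) still denoting the group of \(P\). In \(\kappa_{\gamma\alpha}(E)=\kappa_\alpha(\gamma^{-1}E)\) we may use the function \(\psi\) of \(E\). By \eqref{eq:Ecirc}, this costs \(O(\delta^{-C}\epsilon^2)\). By \eqref{eq:symmetric}, there is a \(\cG_k\)-invariant set \(E^*\) that is \(o(\epsilon_k)\)-close to \(E\) in \(L^1\) on the compact region involved. It remains to estimate
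\[
\int(\chi_{E^*}+U)\dv(\psi\nabla\omega),\qquad U=\int(\chi_E-\chi_{E^*})\circ\gamma\,d\gamma .
\]
The function \(U\) and its base derivatives have \(L^1\) norm \(o(\epsilon_k)\) on every level set of the base coordinates of \(P\). Moving the axis onto \(P\) changes \(\dv(\psi\nabla\omega)\) by \(O(\varkappa\tau_k^{-n})=o(1)\). Two integrations by parts in the base then show that \(U\) contributes \(o(\epsilon_k)\).

For \(E^*\), write \(\nabla\omega=\sum_i\omega_iX_i\), where \(X_i\) runs over \(\partial_1,\ldots,\partial_k,\xi\). The \(\omega_i\) are functions of the base coordinates of \(\alpha\), with \(L^1\) norm \(O(1/\tau_k)\). There are vectors \(e_i\) normal to the axis of \(\alpha\) such that \(X_i+e_i\) generates a subgroup of \(\cG_k\). Lemma~\ref{lem:align}(1) gives \(|e_i|\le C\varkappa\) and \(|\mathsf t(e_i)|\le C\lambda_k^{-4}\epsilon\). By the invariance of \(E^*\) and by \eqref{eq:Ecirc},
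\[
\int_{E^*}\dv(\psi\nabla\omega)=-\sum_i\int_{E^*}\partial_{e_i}(\psi\omega_i)=-\sum_i\int_{E^\circ}\partial_{e_i}(\psi\omega_i)+o(\epsilon).
\]
The distribution \(\partial_e\chi_{E^\circ}\) is homogeneous and independent of \(\xi'\). So the \(i\)th integral equals \(O(1/\tau_k)\int_{E^\circ}\partial_{e_i}(\psi\omega)\). By \eqref{eq:Ecirc} again, this is \(O(|\mathsf t(e_i)|/\tau_k)+o(\epsilon)=o(\epsilon)\). This proves \eqref{eq:kappa}.

\smallskip
\emph{Step 5: the first variation.}
At inactive pairs, a variation can only lower the penalty. Active pairs that see our variations have \(z\ge c\). So minimality and Lemma~\ref{lem:derivatives}(2) give
\[
\Bigl|\int H\varphi\,d\mu+\sum_j\cR_j'[\varphi]\Bigr|\le C\epsilon\|\varphi\|_1 .
\]
Take \(\varphi=\phi_\alpha\). The levels \(j<k\) contribute \(o(\epsilon_k)\) by \eqref{eq:forces}. By Lemma~\ref{lem:feature}(1), \eqref{eq:network} and \eqref{eq:q}, every admissible \(\alpha\) of level \(k\) satisfies
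\[
\ell_\alpha-\kappa_\alpha+\cR_k'[\phi_\alpha]=o(\epsilon_k).
\]
Replace \(\alpha\) by \(\gamma\alpha\) and integrate in \(\gamma\). By \eqref{eq:limits}, \(\int\phi_{\gamma\alpha}\,d\gamma=\chi_{b_\alpha}\psi_{V_\alpha}+o(1)\) uniformly. Here \(\chi_b\ge0\) is the density of the image of \(d\gamma\) under \(\gamma\mapsto\gamma b\). Equations \eqref{eq:invariant}--\eqref{eq:kappa} give
\[
\ell_\alpha/\epsilon_k+\mathcal B\bigl(\overline V,\chi_{b_\alpha}\psi_{V_\alpha}\bigr)\to0\qquad\text{in }L^1_{\rm loc}(p_\alpha\,d\alpha).
\]
In particular, \(\ell_\alpha/\epsilon_k\) is bounded in this space. Multiply by \(\chi(b_\alpha)G'_\alpha\), where \(\chi\ge0\) is a cutoff on the base, and integrate over the labels used in Step~3. With \(\widetilde\chi=\int\chi(b)\chi_b\,db\), \eqref{eq:negative} gives
\[
\int\chi(b_\alpha)\,\frac{\ell_\alpha}{\epsilon_k}\,G'\Bigl(\frac{\ell_\alpha}{\epsilon_k}\Bigr)p_\alpha\,d\alpha=-\mathcal B\bigl(\overline V,\widetilde\chi\psi_{\overline V}\bigr)+o(1)\ge-o(1).
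\]
But \(tG'(t)\le0\) everywhere, and \(tG'(t)\le-\min\{t^2,1\}\) for \(|t|\le\lambda_0\). Hence
\begin{equation}\label{eq:kink}
\ell_\alpha/\epsilon_k\to0\quad\text{locally in \(p_\alpha\,d\alpha\)-measure}.
\end{equation}

\smallskip
\emph{Step 6: the second variation.}
Fix a cutoff \(\chi\) on the base that equals one near \(\{|\xi'|\le1,\ 1\le r\le2\}\). Let \(V_i\) be an orthonormal basis of \(\R^{n-k+1}\). Let \(Y_i\) be \(\chi\psi_{V_i}\) times a smooth extension of the normal of \(\mathbf C\), and put \(\varphi_i=Y_i\cdot\nu\). With \(t=\lambda_k\epsilon\), compare \(E\) with \((\mathrm{id}\pm tY_i)E\). Sum the second differences of \eqref{eq:functional} over \(i\). By minimality, the sum is nonnegative.

The perimeter contributes at most \(C_1t^2\), with \(C_1\) independent of \(A_0\). A level \(j<k\) contributes at most \(C\lambda_0\epsilon_jt=o(t^2)\). To see this, use Lemmas~\ref{lem:derivatives} and~\ref{lem:align}(3) at pairs where the rescaled difference has \(\|u\|\le\epsilon_j\), and use \(|F_j|\le C\lambda_0\epsilon_j^2\le C\lambda_0\epsilon_j\|u\|\) at the others.

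For \(j\ge k\), Lemma~\ref{lem:derivatives}(2) applies, with total error \(O(\epsilon t)=o(t^2)\). The increments of \(a\) are \(\pm t\dot a[\varphi_i]+O(\delta^{-C}t^2)\). Along these segments, \eqref{eq:hessian} gives \(\cR_j''[\varphi_i,\varphi_i]\le o(1)\). At level \(k\), \(\ell_\alpha\) changes by \(O(t)=o(\epsilon_k)\). By \eqref{eq:kink}, \(G''=-A_0\) along the segments, outside a set of labels of measure \(o(1)\). By \eqref{eq:negative}, \(\sum_i\ell_\alpha'[\varphi_i]^2\ge c_0^2/2\) whenever \(\chi=1\) on \(T_\alpha\). With \eqref{eq:mass}, we obtain
\[
0\le\bigl(C_1-cA_0+o(1)\bigr)t^2 ,
\]
where \(c=c(n)>0\) is independent of \(A_0\). This is a contradiction for large \(A_0\).
\end{proof}

The next proposition replaces the monotonicity formula.

\begin{proposition}\label{prop:monotonicity}
Let \(\delta\) be small and \(S=\exp(\epsilon^{-2})\). If \(E\) is a Euclidean minimizer with \(z_1=1/S\) and \(z_0=S\), then for some \(r\in[1,\sqrt S]\),
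\[
\int_{B_r}|y\cdot\nu|\,d\mu\le C\epsilon r^n .
\]
\end{proposition}

\begin{proof}
Put \(\langle y\rangle=(1+|y|^2)^{1/2}\) and
\[
w=\frac{|y\cdot\nu|}{|y|},\qquad d\widehat\mu=\langle y\rangle^{-m}d\mu,\qquad I=\int_{B_{\sqrt S}}w^2\,d\widehat\mu .
\]
Let \(\zeta(y)=\langle y\rangle^{-m}\chi(|y|/\sqrt S)\), where \(\chi\) decreases from one to zero on \([1,2]\). The function \(m\zeta+y\cdot\nabla\zeta\) is \(O(\langle y\rangle^{-m-2})\), apart from a term \(O(S^{-m/2})\) on the last annulus. By the area bound,
\[
\int\dv_\Sigma(\zeta y)\,d\mu\ge cI-C .
\]

We vary \(E\) by the flow of \(-\zeta y\). Let \(\varrho(x,z)\) be smooth, homogeneous of degree one, comparable to \(|x|+z\), and equal to \(|x|\) for \(|x|\ge z/2\). Let \(\widehat\zeta(x,z)\) be the value of \(\zeta\) at radius \(\varrho\). In the penalty term, change variables by the flow of \(-\widehat\zeta\cdot(x,z)\). The divergence of this field with respect to \(z^{-2}dx\,dz\) is minus the value of \(m\zeta+y\cdot\nabla\zeta\) at radius \(\varrho\). By Lemma~\ref{lem:apriori}(2), the active \(x\in B_r\) at scale \(z\le r\) have volume at most \(Cr^n(z/r)^4\). So the Jacobian term and the boundary term at \(z=z_1\) are \(O(1)\).

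What remains at the pair \((x,z)\) is the variation of \(E\) along the thin measure
\[
u_{x,z}=-\bigl(\zeta(y)-\widehat\zeta(x,z)\bigr)(y\cdot\nu)\,\mu .
\]
Minimality and Lemma~\ref{lem:derivatives} give
\begin{equation}\label{eq:mono1}
I\le C+C\int_{\rm active}\Bigl(\epsilon z^{-n}|u_{x,z}|(B_{R_*z}(x))+\sum_k\epsilon_k\int_{\text{level }k}[u_{x,z}]_\alpha\,p_\alpha\,dc\Bigr)\frac{dx\,dz}{z^2}.
\end{equation}
On \(B_{R_*z}(x)\) we have
\begin{equation}\label{eq:osc}
|\zeta-\widehat\zeta|\le C\langle y\rangle^{-m}\min\{1,z/\langle y\rangle\},
\end{equation}
and the left side vanishes for \(|y|\ge C\sqrt S\).

This bound improves on admissible tubes. In the frame of \(\alpha\), let \(\xi_0\) be the position of the origin. Put \(X=(\xi-\xi_0)/(1+|\xi_0|)\), so that \(e=-\xi_0''/(1+|\xi_0|)\). On \(T\), the function \(|\xi-\xi_0|^2\) oscillates by at most \(C(1+|\xi_0|)(\tau_k+|e|)\). If \(|e|\le1/10\), then \(|y|\) is comparable to \(|x|+z\) on \(T_\alpha\), and \(\widehat\zeta(x,z)=\zeta(x)\) with \(x\in T_\alpha\). So in all cases \eqref{eq:osc} gains the factor \(C(\tau_k+|e|)\) on \(T_\alpha\). Moreover,
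\[
\sd_{10}(X)\le CW(y,z),\qquad W(y,z)=z^{-m}\int_{B_{Cz}(y)}w\,d\mu\qquad(y\in T_\alpha).
\]
Lemma~\ref{lem:align}(1) gives \(\epsilon_k(\tau_k+|e|)\le C(\epsilon+\lambda_0^{-1}W)\). By \eqref{eq:mono1} and Lemma~\ref{lem:align}(3),
\[
I\le C+C\sum_{z\in2^{\mathbb Z}}\int_{\{|y|\le C\sqrt S,\ \rho\le Cz\}}\min\{1,\langle y\rangle/z\}\bigl(\epsilon+\lambda_0^{-1}W(y,z)\bigr)w\,d\widehat\mu .
\]

The terms with \(z\ge\sqrt S\) sum to \(O(1)\). In the others use \(wW\le w^2+Cz^{-m}\int_{B_{Cz}(y)}w^2d\mu\) and Fubini's theorem. Here \(\rho\le Cz\) persists on \(B_{Cz}(y)\) with a larger constant, and
\[
z^{-m}\int_{B_{Cz}(y')}\min\{1,\langle y\rangle/z\}\,d\widehat\mu(y)\le C\max\{z,\langle y'\rangle\}^{-m}.
\]
With \(\mathfrak l=1+\log_+(\langle y\rangle/\rho)\), we obtain
\[
I\le C+C\int_{B_{C\sqrt S}}\bigl(\epsilon w+\lambda_0^{-1}w^2\bigr)\mathfrak l\,d\widehat\mu .
\]
By Lemma~\ref{lem:apriori}(2), the part of this ball where \(\mathfrak l>t\) has \(\widehat\mu\)-measure at most \(Ce^{-3t}\log S\). Apply Cauchy--Schwarz to the first term, and split the second at \(\mathfrak l=|\log\epsilon|\). This gives
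\[
I\le C+\bigl(\tfrac12+C\lambda_0^{-1}|\log\epsilon|\bigr)(I+C)+C\epsilon^2\log S .
\]
Hence \(I\le C\epsilon^2\log S\), and
\[
\int_1^{\sqrt S}r^{-n}\int_{B_r}|y\cdot\nu|\,d\mu\,\frac{dr}r\le C\int_{B_{\sqrt S}}w\,d\widehat\mu\le C\epsilon\log S.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:regular}
Let \(M\) be closed. If \(\delta\) is small, \(z_0\) is small in terms of \(\delta\), and \(z_1=z_0/S^2\), then every minimizer of \eqref{eq:functional} has \(\rho\ge z_1\) everywhere. Its boundary is a closed embedded hypersurface of class \(W^{2,p}\) for all \(p<\infty\).
\end{theorem}

\begin{proof}
Suppose not. Then for a sequence \(\delta\to0\) there are counterexamples with \(z_0\) arbitrarily small. For each \(\delta\), rescale by \(S/z_0\) at a point with \(\rho<z_1\), and let \(z_0\to0\). The penalty term is continuous under \(L^1_{\rm loc}\) convergence. So the limit is a Euclidean minimizer with \(z_1=1/S\) and \(z_0=S\), and \(\fe(0,r)\ge2\theta\) for \(r\ge1/S\). Take \(r\) from Proposition~\ref{prop:monotonicity} and rescale by \(10/r\). Then \(\sd_1^0\le C\epsilon=o(\epsilon_0)\), which contradicts Proposition~\ref{prop:symmetry}. The last assertion follows from Lemma~\ref{lem:apriori}(1).
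\end{proof}

\section{Stability and change of weight}\label{sec:stability}

For \(n\ge8\), take minimizers from Theorem~\ref{thm:regular} along a sequence \(\delta\to0\), so that \(\Lambda\to0\). By Lemma~\ref{lem:apriori}(3), a subsequence converges in \(L^1\) to a minimizer \(\Omega\) of \(\cJ\). By part (1) of that lemma, the boundaries \(\Sigma\) accumulate only on \(\spt|D\chi_\Omega|\). Write \(\|v\|_{1,2}^2=\int_\Sigma(|\nabla v|^2+v^2)\,d\mathfrak m\) and
\[
\cQ(v)=\int_\Sigma\Bigl(|\nabla v|^2-\bigl(|A|^2+\operatorname{Ric}(\nu,\nu)+\nabla^2f(\nu,\nu)+\nu\Phi\bigr)v^2\Bigr)d\mathfrak m .
\]
For exact minimizers, inequalities like the next one appear in \cite{Lohkamp} and \cite[Section~3]{Bi}.

\begin{lemma}\label{lem:hardy}
Along the sequence, \(\int_\Sigma\rho^{-2}v^2\,d\mathfrak m\le C\|v\|_{1,2}^2\).
\end{lemma}

\begin{proof}
Embed \(M\) isometrically in a Euclidean space. There the mean curvature of \(\Sigma\) is at most \(C+C\Lambda/\rho\). The weighted monotonicity formula~\cite[Section~18]{Simon} gives
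\[
|v|\le C\,\mathsf I\bigl(|\nabla v|+|v|+\Lambda|v|/\rho\bigr),\qquad\mathsf Iu(y)=\int|y-y'|^{1-m}u(y')\,d\mu(y').
\]
For \(1<s<3\), Lemma~\ref{lem:apriori} gives \(\int_{B_r}\rho^{-s}d\mu\le Cr^{m-s}\), and \(\rho\ge c\rho(y)\) on \(B_{\rho(y)/2}(y)\). Hence \(\mathsf I\rho^{-s}\le C\rho^{1-s}\). Use this with \(s=3/2\) and \(s=5/2\). Schur's test with the function \(\rho^{-3/2}\) shows that \(\rho^{-1}\mathsf I\) is bounded on \(L^2\). Since \(\rho\ge z_1\), the term with \(\Lambda\) is finite and can be absorbed.
\end{proof}

\begin{lemma}\label{lem:stable}
With \(H_f=H-\nu f\), and uniformly in \(v\),
\begin{equation}\label{eq:almost}
\cQ(v)\ge-o(1)\|v\|_{1,2}^2,\qquad\int_\Sigma|H_f^2-\Phi^2|\,v^2\,d\mathfrak m\le o(1)\|v\|_{1,2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
The second bound follows from \(|H_f-\Phi|\le C\Lambda/\rho\) and Lemma~\ref{lem:hardy}.

Fix \(L>2\). First suppose that \(v\) is supported in a ball of radius \(r\), at points where \(\rho\ge cr/L^3\). We claim that \(\cQ(v)\ge-o(1)\int(|\nabla v|^2+\rho^{-2}v^2)\,d\mathfrak m\), uniformly in the ball. Given a sequence of balls, rescale by \(1/r\) and pass to a subsequence. The sets converge to a perimeter minimizer in \(\R^n\), or to a rescaled minimizer of \(\cJ\). The supports stay in a compact part of the regular set of the limit. The weighted mean curvatures converge uniformly there, so the boundaries converge in \(W^{2,p}\) for all \(p\). The claim follows from the stability of the limit.

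The function \(\widetilde\rho(y)=\inf_{y'}(\rho(y')+\dist(y,y'))\) is Lipschitz and comparable to \(\rho\). Take a quadratic partition of unity in the variable \(\log\widetilde\rho/\log L\), whose \(j\)th member is supported in \(\{L^{j-1}\le\widetilde\rho\le L^{j+1}\}\). Multiply that member by a quadratic partition of unity of \(M\) at scale \(L^{j+2}\). We obtain functions \(\chi_i\) with
\[
\sum\chi_i^2=1,\qquad\sum|\nabla\chi_i|^2\le C(\rho\log L)^{-2}.
\]
The claim applies to each \(\chi_iv\). By Lemma~\ref{lem:hardy},
\[
\cQ(v)=\sum\cQ(\chi_iv)-\int\sum|\nabla\chi_i|^2v^2\,d\mathfrak m\ge-\bigl(o(1)+C/\log^2L\bigr)\|v\|_{1,2}^2 .
\]
Now let \(L\to\infty\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bubble}]
If \(n\ge8\), approximate each \(\Sigma\) in \(W^{2,p}\), \(p>n\), by a smooth hypersurface, so closely that \eqref{eq:almost} persists. If \(n\le7\), use a minimizer of \(\cJ\) itself. Since \((n-1)|A|^2\ge H^2\), completing the square as in \cite[Lemma~2.1]{Bi} gives
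\[
\mathcal D=|A|^2+\frac{(\nu f)^2}{N-n}-\frac{H_f^2}{N-1}\ge0 .
\]
The Gauss equation gives
\[
\cS_{N-1}(g|_\Sigma,f)=\cS_N(g,f)-2\bigl(\operatorname{Ric}+\nabla^2f\bigr)(\nu,\nu)+H_f^2+\frac{(\nu f)^2}{N-n}-|A|^2 .
\]
Put \(\sigma_*=\cS_N(g,f)+\frac N{N-1}\Phi^2+2\nu\Phi\). Then
\begin{align*}
\mathcal X(v)&:=\int_\Sigma\Bigl(2|\nabla v|^2+\bigl(\cS_{N-1}(g|_\Sigma,f)-\sigma_*\bigr)v^2\Bigr)d\mathfrak m\\
&\phantom{:}=2\cQ(v)+\int_\Sigma\Bigl(\mathcal D+\frac N{N-1}(H_f^2-\Phi^2)\Bigr)v^2\,d\mathfrak m .
\end{align*}
By \eqref{eq:almost}, \(\mathcal X(v)\ge-o(1)\|v\|_{1,2}^2\). If we keep one copy of \(\cQ\) and use \(|A|^2\le\mathcal D+C(1+H_f^2)\), we also get \(\mathcal X(v)\ge\frac12\|v\|_{1,2}^2-C\|v\|_2^2\). A convex combination of the two bounds gives \(\mathcal X(v)\ge-\varepsilon_i\|v\|_2^2\) with \(\varepsilon_i\to0\).

Let \(\mathsf L\) be the operator of the form \(\mathcal X\), and let \(u>0\) be a first eigenfunction on each component of \(\Sigma\). As in \cite[Lemma~2.2]{Bi}, direct computation gives
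\[
\cS_N(g|_\Sigma,f-\log u)=\sigma_*+\frac{\mathsf Lu}u+\frac{N-n}{N-n+1}\Bigl|d\log u+\frac{df}{N-n}\Bigr|^2\ge\sigma_*-\varepsilon_i.\qedhere
\]
\end{proof}

\section{Dimension descent}\label{sec:descent}

We use the barrier argument of \cite[Lemma~4.2]{Bi}. Let \(D^\pm\subset M\) be smooth open sets with disjoint closures. Extend the outward normal of \(D^+\) to a field \(\xi\) with \(|\xi|\le1\). Then
\[
\cJ(E\cup D^+)-\cJ(E)\le\int_{D^+\setminus E}\bigl(\dv\xi-df(\xi)-\Phi\bigr)d\mathfrak m .
\]
The same argument applies to the complement. So there is \(L\), independent of \(\Phi\), such that if \(\pm\Phi\ge L\) on \(D^\pm\), every minimizer of \(\cJ\) contains \(D^+\) and misses \(D^-\). The sets \(\Omega_i\) of Theorem~\ref{thm:bubble} then separate given compact subsets of \(D^+\) and \(D^-\) for large \(i\).

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Choose \(\bar d_i<d_i\) close to \(d_i\). Choose smooth functions \(u_i\) on \(X\) with \(|du_i|\le1\), \(u_i<0\) on \(B_i^-\), and \(u_i>\bar d_i\) on \(B_i^+\). Extend \(g,f,u_i\) to a closed manifold \(M_0\supset X\) of dimension \(n\). On \((0,\bar d_i)\), put
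\[
\varphi_i(t)=-\frac{2\pi(N-1)}{N\bar d_i}\cot\frac{\pi t}{\bar d_i},\qquad\sigma_i=\frac{4\pi^2(N-1)}{N\bar d_i^2}.
\]
Then \(2\varphi_i'=\frac N{N-1}\varphi_i^2+\sigma_i\).

Suppose a closed weighted submanifold \((M_{i-1},f_{i-1})\) has been constructed, starting from \(f_0=f\). Choose smooth open sets in \(M_{i-1}\) with
\[
B_i^-\cap M_{i-1}\subset D^-\subset\{u_i<0\},\qquad B_i^+\cap M_{i-1}\subset D^+\subset\{u_i>\bar d_i\}.
\]
Set \(\Phi=\varphi_i\circ\eta\circ u_i\), where \(\eta:\R\to(0,\bar d_i)\) is smooth and \(0\le\eta'\le1\). Take \(\eta(0)\) and \(\eta(\bar d_i)\) so close to the endpoints that \(\pm\Phi\ge L\) on \(D^\pm\). On \(X\) we have \(2|d\Phi|\le\frac N{N-1}\Phi^2+\sigma_i\). Theorem~\ref{thm:bubble} gives a smooth boundary \(M_i\subset M_{i-1}\) separating \(B_i^+\) from \(B_i^-\), and a weight \(f_i\), with
\[
\cS_N(g|_{M_i},f_i)\ge\cS_N(g|_{M_{i-1}},f_{i-1})-\sigma_i-\frac\varepsilon{2l}\quad\text{on }M_i\cap X.
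\]
Extend a defining function of \(M_i\subset M_{i-1}\) to \(h_i\in C^\infty(M_0)\) with \(\pm h_i>0\) on \(B_i^\pm\). Then \(0\) is a regular value of \(h=(h_1,\ldots,h_l)\), and \(Y=M_l\cap X\) is the required fibre.

For sharpness, note that if \(d=\dim Y\ge2\), then \(\widehat g=e^{-2f_Y/(d-1)}g|_Y\) satisfies
\begin{equation}\label{eq:conformal}
e^{-2f_Y/(d-1)}R_{\widehat g}=R_{g|_Y}+2\Delta f_Y-\frac{d-2}{d-1}|df_Y|^2\ge\cS_N(g|_Y,f_Y).
\end{equation}
Use the example from \cite{Bi},
\[
g=dt^2+(\cos t)^{4/N}|dx|^2,\qquad f=2\Bigl(\frac nN-1\Bigr)\log\cos t,
\]
on \([-a,a]\times[-L,L]^{l-1}\times\mathbb T^{n-l}\). It has \(\cS_N=4(N-1)/N\). Also \(\sum d_i^{-2}\to\pi^{-2}\) as \(L\to\infty\) and then \(a\uparrow\pi/2\). Every fibre maps to \(\mathbb T^{n-l}\) with nonzero degree, so it cannot have \(\cS_N>0\). For \(d\le1\) this follows by integration, and for \(d\ge2\) from \eqref{eq:conformal} and \cite[Theorem~A]{BZ}. Thus no smaller coefficient is possible.
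\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
We use the bordism theorem that goes back to Gromov--Lawson~\cite{GL}; see \cite[Section~2.1]{EW} for the general form. Suppose two closed manifolds of dimension at least five are bordant over a fibration \(B\to BO\), and the structure map of the first to \(B\) is \(2\)-connected. If the second admits positive scalar curvature, then so does the first.

Let \(Y=h^{-1}(0)\) be a fibre in \(Y_0\times[-1,1]^l\). The linear homotopy from \(h\) to the projection onto the cube has no zero on the boundary. After a small perturbation, its zero set is a bordism from \(Y\) to \(Y_0\) with trivial normal bundle. Its stable normal bundle is therefore pulled back from \(Y_0\). Take for \(B\to BO\) the normal map of \(Y_0\), made into a fibration. The theorem shows that no fibre admits positive scalar curvature. Part (1) now follows from \eqref{eq:conformal} and Theorem~\ref{thm:cube}, with \(f=0\) and \(N\downarrow n\).

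For (2), it suffices to treat \(Y_0\times\R\), which covers \(Y_0\times S^1\). Suppose \(g\) is complete with \(R_g>0\). Choose a smooth \(u\) with \(|du|\le1\) that tends to \(\pm\infty\) at the two ends. Choose an even \(0\le\sigma\in C_c^\infty(\R)\) with \(\sigma(0)>0\) and \(\sigma\circ u<R_g\). The solution of
\[
2\varphi'=\varphi^2+\sigma,\qquad\varphi(0)=0,
\]
tends to \(\pm\infty\) at finite times \(\pm t_*\). Take \(X=Y_0\times[-L,L]\) so large that \(\pm u>t_*\) on its two boundary components. Repeat the descent above with \(l=1\), \(N=\infty\), \(f=0\), and \(\varphi\) in place of \(\varphi_1\). It gives a fibre with \(\cS_\infty>0\). By \eqref{eq:conformal} this fibre admits positive scalar curvature, a contradiction.
\end{proof}

\end{document}
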